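# Pontryagin classes of free contact circle actions on the standard sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the orbit space of a free contact circle action on the standard contact sphere $\mathbb S^{2n-1}$ has the Pontryagin classes of $\mathbb{CP}^{n-1}$. For $n\geq4$, such actions therefore fall into finitely many smooth conjugacy classes, and on $\mathbb S^7$ all of them are smoothly conjugate to the Hopf action. The proof uses microlocal sheaf theory to show that the Browder–Livesay invariant vanishes for certain families of contact involutions.

## 1. Introduction

The orbit space of a free circle action on a homotopy $(2n-1)$-sphere is homotopy equivalent to $\mathbb{CP}^{n-1}$. For $n\geq 4$ there are infinitely many such actions, told apart by the Pontryagin classes of their orbit spaces [MY, Hs]. Infinitely many of them live on $\mathbb S^7$ itself. Which of these actions preserve the standard contact structure?

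This question arises in two settings. Drobnjak and Uljarević [DU] linked free contact circle actions on $\mathbb S^{2n-1}$ to exotic symplectomorphisms of the ball. They showed that if the ball has no exotic symplectomorphism, then every such action satisfies a homological condition, called topological symmetry.

The second setting is that of Zoll contact forms, whose Reeb flows are free circle actions. Their classification on spheres is tied to the uniqueness problem for symplectic structures on projective space; see [MR]. Zhou [Zh] recently proved that a symplectic manifold with one line through two generic points is homotopy equivalent to a projective space. He asked whether its characteristic classes can also be determined.

We determine the Pontryagin classes for all free contact circle actions on the standard sphere. No assumption is made on the symplectomorphisms of the ball, and the action need not be transverse to the contact distribution.

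**Theorem 1.1.** *Let the circle act freely on the standard contact sphere $\mathbb S^{2n-1}$ by contactomorphisms. Let $B$ be the orbit space and $h\in H^2(B;\mathbb Z)$ the Euler class of the action. Then*
$$p(B)=(1+h^2)^n .$$

Surgery theory turns this into statements about the actions themselves.

**Corollary 1.2.**

1. *For $n\geq4$, the standard contact $\mathbb S^{2n-1}$ has only finitely many free contact circle actions up to conjugation by diffeomorphisms.*
2. *Every free contact circle action on the standard $\mathbb S^7$ is smoothly conjugate to the Hopf action.*
3. *For $k\geq2$, every free contact action of $SU(2)$ on the standard $\mathbb S^{4k+3}$ is topologically conjugate to the linear one.*

**Corollary 1.3.** *Let $(B,\omega)$ be a closed integral symplectic manifold of dimension $2m$ whose Boothby–Wang bundle is contactomorphic to the standard sphere. Then $B$ has the Pontryagin classes of $\mathbb{CP}^m$. If $m=3$, then $B$ is diffeomorphic to $\mathbb{CP}^3$.*

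Theorem 1.1 stops short of topological linearization of circle actions. Sullivan classifies homotopy projective spaces by integer invariants and by invariants in $\mathbb Z_2$ [Wa2, §14C]. We show that the former vanish, but we do not compute the latter. We also make no claim about conjugacy by contactomorphisms.

The proof studies the involution contained in the circle, in families twisted by the circle action. The Browder–Livesay invariants of these families determine $p(B)$. On the other hand, the chords $g(x)-x$ of a contact involution $g$ form a Legendrian submanifold, which carries a distinguished sheaf. Duality for this sheaf forces the invariants to vanish (Proposition 4.1).

The duality in question is that of Sabloff [Sa], in its sheaf-theoretic form [Li]. The generating functions are those of Givental [Gi] and Théret [Th]. Generating functions were used earlier to restrict the surgery invariants of nearby Lagrangians [AACK, AG].

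Section 2 collects the tools. Section 3 replaces a twisted family of contact spheres by a linear one. Section 4 derives the results above from Proposition 4.1, which is proved in Section 5.

## 2. Preliminaries

### 2.1. Notation and conventions

We assume $n\geq2$. Cohomology is rational unless stated otherwise, and $\dim$ of a graded space is its total dimension. Contactomorphisms preserve the coorientation.

For a Hermitian vector space $V$ with symplectic form $\omega$, the unit sphere $S(V)$ carries the standard contact structure. A contactomorphism of $S(V)$ lifts uniquely to a symplectomorphism of $V\setminus0$ that commutes with positive scaling. We extend the lift by $0\mapsto0$ and denote it by the same letter. These conventions apply fibrewise to Hermitian vector bundles.

### 2.2. The Browder–Livesay invariant

Let $E$ be a closed oriented manifold of dimension $2k+1$, with $k$ odd. Let $g$ be a free, orientation-preserving involution of $E$. Write $E=A\cup gA$, where $A$ is a compact domain with boundary $N=A\cap gA$. The formula
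$$b(u,v)=\int_N u\cup g^*v$$
defines a symmetric form on the image of $H^k(A)\to H^k(N)$. Its signature is the Browder–Livesay invariant $\beta(E,g)$ [BL].

By Hirzebruch and Jänich [HJ], $\beta$ does not depend on $A$. Moreover, if $(E,g)$ bounds an oriented manifold $Z$ with involution, then, up to a universal sign,
$$\beta(E,g)=\operatorname{sign}(g,Z)-\operatorname{sign}(Z^g\cdot Z^g).\tag{2.1}$$
Here $Z^g\cdot Z^g$ is the self-intersection of the fixed set.

### 2.3. Generating functions

Let $V\to U$ be a Hermitian bundle and $\phi$ a fibrewise contactomorphism of $S(V)$. For $x\in V$ put
$$\xi(x)=\phi(x)-x,\qquad m(x)=\tfrac12(x+\phi(x)).$$

**Definition 2.1.** A *generating function* for $\phi$ is a $C^1$ function $F(\xi,w)$ on a vector bundle $V\oplus W$, homogeneous of degree 2 on fibres, with two properties.

1. In each fibre, $(\xi,\partial_\xi F)$ maps $\{\partial_wF=0\}$ bijectively onto $\{(\xi(x),\omega(m(x),\cdot))\}$.
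2. Near every nonzero point of $\{\partial_wF=0\}$, the function $F$ is smooth and $\partial_wF$ is fibrewise transverse to zero.

If $\phi$ is $C^1$-close to the identity, there is a homogeneous function $f$ with $df(m(x))=\omega(\xi(x),\cdot)$. Then $f(w)+\omega(w,\xi)$ generates $\phi$.

If $F_i$ generates $\phi_i$, then $\phi_1\circ\phi_2$ is generated by
$$(F_1\#F_2)(\xi;\xi_1,w_1,w_2)=F_1(\xi_1,w_1)+F_2(\xi_2,w_2)+\tfrac12\omega(\xi_1,\xi_2),\qquad \xi_2=\xi-\xi_1 .$$
Indeed, the equation $\partial_{\xi_1}=0$ says that the first chord starts where the second ends. It follows that if $\phi$ is contact isotopic to the identity in every fibre, then it has a generating function near each point of $U$.

### 2.4. Sheaves

We follow [KS] and work over a field $\Bbbk$, equal to $\mathbb Q$ unless stated otherwise. All functors are derived. We write $D$ for Verdier duality and $D'=\mathcal Hom(-,\Bbbk)$. We use the following facts.

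**(S1)** [Ta, GS] On $Y\times\mathbb R$, let $\tau$ be dual to the coordinate $t$. Convolution with $\Bbbk_{[0,\infty)}$ projects onto a full subcategory $\mathcal T$. The right orthogonal of $\mathcal T$ consists of the complexes with microsupport in $\{\tau\leq0\}$. If $Y$ is a vector bundle, the fibrewise Fourier–Legendre transform is an equivalence on $\mathcal T$.

**(S2)** [KS, §§4.3–4.4] Let $K$ be constructible, and let $\dot\rho$ be the projection of the cotangent bundle minus its zero section. There is a distinguished triangle
$$D'K\otimes K\to\mathcal Hom(K,K)\to\dot\rho_*\,\mu hom(K,K)\xrightarrow{+1}.$$
The second arrow respects composition. If, off the zero section, $K$ has a smooth Lagrangian microsupport $\Lambda$ and is simple along it, then the identity gives $\mu hom(K,K)\cong\Bbbk_\Lambda$ there [KS, §7.5; Gu].

**(S3)** [KS, §8.4] For constructible $K$, the isomorphism $\mathcal Hom(K,K)\cong\mathcal Hom(D'K,D'K)$ lifts to $\mu hom$, covering the antipodal map. Both sides are microlocalizations of $D(K\boxtimes DK)$ along the diagonal, and the isomorphism exchanges the two factors.

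Let $Y,W\to U$ be vector bundles and $G(y,w)$ a function on $Y\oplus W$. Pushing forward along $W$, we define
$$K_G=\operatorname{pr}_!\,\Bbbk_{\{G\leq t\}}\in\mathcal T .$$
The stalk at $(y,t)$ is $H_c^*(\{G(y,\cdot)\leq t\})$. The proper pushforward of $K_G$ to $Y$ vanishes, because closed half-lines have no compactly supported cohomology.

**Lemma 2.2.** *Let $G$ be $C^1$ and fibrewise homogeneous of degree 2, with $\partial_wG(0,w)\neq0$ for $w\neq0$. Off the zero section, the microsupport of $K_G$ lies in*
$$\{(y,G;\ \tau(dt-d_yG)) : \partial_wG=0,\ \tau>0\}.$$
*The complex is simple at such a covector if it comes from a single point $(y,w)$, near which $G$ is smooth and $\partial_wG$ is transverse to zero. The stalks vanish below all critical values and are finite-dimensional at regular values.*

*Proof.* Compactify the fibres of $W$ to balls, using $r=1/|w|$ and $\theta=w/|w|$. Near $r=0$, the set $\{G\leq t\}$ is given by $G(ry,\theta)\leq tr^2$.

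By Euler's identity, $0$ is a regular value of $\theta\mapsto G(0,\theta)$. So the strata at $r=0$ submerse onto $Y\times\mathbb R$ and contribute no microsupport. The statements on microsupport and simplicity now follow from those for proper direct images [KS, Proposition 5.4.4 and §7.5].

At a regular value, the sublevel set is a compact manifold with corners with one face removed. Below all critical values, it is a product with a closed half-line. ∎

## 3. Bundles of contact involutions

Fix a free contact circle action on $M=\mathbb S^{2n-1}$, and let $g$ be the element of order two. Let $X=(S^2)^j$, where $0\leq j\leq n-2$ and $n+j$ is even. A principal circle bundle $C\to X$ gives a bundle of contact spheres
$$E_C=M\times_{S^1}C,$$
on which $g$ acts fibrewise. Its dimension is congruent to 3 modulo 4.

The structure group of $E_C$ need not reduce to $U(n)$. We correct this by a modification in two small balls, using the following standard fact (compare [CS]).

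**Lemma 3.1.** *Let $\mathcal G$ be the group of contactomorphisms of $M$ supported in the interior of a standard Darboux ball. Then $\mathcal G\to\operatorname{Cont}(M)/U(n)$ is a weak homotopy equivalence.*

*Proof.* The group $\operatorname{Cont}(M)$ fibres over the space of contact embeddings of a standard ball. By rescaling, this space is equivalent to the unitary frame bundle of the contact distribution, on which $U(n)$ acts simply transitively. The fibre is equivalent to the group of compactly supported contactomorphisms of $M\setminus\{\mathrm{pt}\}\cong\mathbb R^{2n-1}$. Rescaling again identifies that group with $\mathcal G$ up to homotopy. ∎

**Lemma 3.2.** *There are a circle bundle $C\to X$ with Euler class $z$, a Hermitian bundle $V\to X$ of rank $n$, and a fibrewise contact involution $g'$ of $S(V)$, such that:*

1. $\int_Xz^j\neq0$;
2. *in each fibre, $g'$ is conjugate to $g$ by a contactomorphism;*
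3. $\beta(S(V),g')=\beta(E_C,g)$.

*Proof.* Start with the bundle $C$ whose Euler class is the sum of the standard generators of $H^2(X;\mathbb Z)$. Since $\dim X<2n-1$, the bundle $E=E_C$ has a section. Thicken it to a bundle $\mathcal D\subset E$ of Darboux balls so small that $\mathcal D\cap g\mathcal D=\emptyset$.

Let $\mathcal G_x$ be the group of contactomorphisms supported in the interior of $\mathcal D_x$. Let it act on $E_x$ by
$$u\mapsto u\circ gug^{-1}.$$
This action commutes with $g$. It induces an action on the space of linear structures
$$\mathcal L_x=\{\text{contactomorphisms }M\to E_x\}/U(n).$$
The homotopy quotients $\mathcal Q_x=E\mathcal G_x\times_{\mathcal G_x}\mathcal L_x$ form a bundle $\mathcal Q\to X$.

The involution $g$ is isotopic to the identity. So, under the identification of Lemma 3.1, the map $\pi_i\mathcal G_x\to\pi_i\mathcal L_x$ is multiplication by 2. By the homotopy exact sequence, every element of $\pi_i\mathcal Q_x$ with $i\geq1$ has order dividing 4.

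Let $\mu:X\to X$ be a product of cellular maps of degree 4. Suppose $\mathcal Q$ has a section over the $(2i-2)$-skeleton. Pulling back by $\mu$ multiplies the obstruction on each $2i$-cell by $4^i$, and so kills it. After at most $j$ pullbacks, $\mathcal Q$ has a global section. Property 1 is preserved.

The section gives a torsor $\mathcal P$ for the bundle of groups $\mathcal G$, together with a linear structure on $E'=\mathcal P\times_{\mathcal G}E$. After smoothing, we have $E'=S(V)$. The involution $g$ induces $g'$, and property 2 holds.

Finally, choose $A\subset E$ as in Section 2.2, with $\mathcal D$ in its interior. The bundles $E$ and $E'$ agree outside $\mathcal D\cup g\mathcal D$. By the Alexander trick, the group of homeomorphisms of a disc relative to its boundary is contractible. Hence the corresponding domain $A'\subset E'$ is homeomorphic to $A$ relative to $N$. The two forms $b$ therefore coincide. ∎

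## 4. Contact involutions and Pontryagin classes

The following proposition is proved in Section 5.

**Proposition 4.1.** *Let $X$ be a closed, simply connected manifold. Let $V\to X$ be a Hermitian bundle with a nowhere vanishing section, such that $\dim S(V)\equiv3\pmod 4$. Let $g$ be a free fibrewise contact involution of $S(V)$ that is contact isotopic to the identity in each fibre. Then $\beta(S(V),g)=0$.*

*Proof of Theorem 1.1.* Orient $B$ by $h^{n-1}$. Let $L$ denote the Hirzebruch class, and put
$$\Delta=L(B)-(h/\tanh h)^n .$$
We must show that $\Delta=0$. The signature theorem gives $\int_B\Delta=0$.

Let $0\leq j\leq n-2$ with $n+j$ even, and take $X$ and $C$ as in Lemma 3.2. The bundle $V$ has a nowhere vanishing section because $2j<2n$. So Proposition 4.1 gives $\beta(E_C,g)=0$.

The manifold $E_C$ is a circle bundle over $B\times X$. For a suitable choice of the sign of $z$, its Euler class is $h+z$. Let $Z$ be the associated disc bundle, on which $g$ acts by $-1$. This involution is isotopic to the identity, and its fixed set is $B\times X$. Since $L(X)=1$, formula (2.1) becomes
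$$\operatorname{sign}(Z)=\int_{B\times X}L(B)\tanh(h+z).\tag{4.1}$$

The left side depends only on the ring $H^*(B\times X)$ and the class $h+z$. It is therefore the same as for the Hopf action. Equation (4.1) holds for the Hopf action too, by Proposition 4.1. Subtracting and integrating over $X$, we obtain
$$\int_B\Delta\cdot\tanh^{(j)}(h)=0,$$
where $\tanh^{(j)}$ is the $j$-th derivative. When $n+j$ is odd, this equality holds for degree reasons.

The function $\tanh^{(j)}$ is a polynomial in $\tanh$ of degree exactly $j+1$. Hence $\int_B\Delta\cdot(\tanh h)^i=0$ for $0\leq i\leq n-1$. These powers span $H^*(B)$, so $\Delta=0$ by Poincaré duality. The $L$-class determines the rational Pontryagin classes, and $H^*(B;\mathbb Z)$ is torsion free. ∎

*Proof of Corollary 1.2.* A free circle action is determined up to smooth conjugacy by the pair $(B,h)$. For $n\geq4$, the smooth structure set of $\mathbb{CP}^{n-1}$ injects into $[\mathbb{CP}^{n-1},G/O]$. The Pontryagin classes determine an element of this group up to finite ambiguity. This proves 1.

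For 2, we use Wall's theorem [Wa1]. A closed, simply connected spin 6-manifold with torsion-free homology is determined by its third Betti number, its cubic form on $H^2$, and $p_1$. Every isomorphism of these data is induced by a diffeomorphism.

For 3, the orbit space $Q$ is homotopy equivalent to $\mathbb{HP}^k$ by the classifying map. The orbit space $B$ of a circle subgroup is an $S^2$-bundle over $Q$, and $p(B)=p(Q)(1+4h^2)$. So $Q$ has the Pontryagin classes of $\mathbb{HP}^k$. The group $[\mathbb{HP}^k,G/\mathrm{Top}]$ is torsion free, and hence the normal invariant vanishes. By the surgery exact sequence, the classifying map is homotopic to a homeomorphism. This homeomorphism lifts to the required conjugacy. ∎

Corollary 1.3 follows by applying Theorem 1.1 and Corollary 1.2 to the Reeb flow of the Boothby–Wang form.

## 5. Sheaf theory

This section proves Proposition 4.1. Steps 1–3 attach a sheaf to $g$. Steps 4–6 study its endomorphisms. Steps 7 and 8 use them to find a half-dimensional isotropic subspace for the form $b$.

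Let $n$ be the rank of $V$. We may assume that $X$, $V$ and $g$ are real analytic. To see this, give the bundle $S(V)/g$ an analytic structure and approximate its fibrewise contact form by an analytic one. By Gray's theorem, its double cover is still contactomorphic to $S(V)$. Approximate this identification by an analytic bundle map, and correct it by Gray's flow, which is analytic.

Regard $V\times\mathbb R$ as a bundle of Heisenberg groups over $X$, with product
$$(\xi_1,t_1)(\xi_2,t_2)=\big(\xi_1+\xi_2,\ t_1+t_2+\tfrac12\omega(\xi_1,\xi_2)\big).$$
Inversion is $\iota(\xi,t)=(-\xi,-t)$. Let $*$ be fibrewise convolution with proper supports. It is associative, and its unit on $\mathcal T$ is
$$\delta=\Bbbk_{\{\xi=0,\ t\geq0\}}.$$
By base change, $K_{F_1}*K_{F_2}\cong K_{F_1\#F_2}$.

**Step 1** (Generating functions of the identity). *If $F$ generates the identity over a contractible open set $U\subset X$, then $K_F$ is a shift of $\delta$. This holds over any field.*

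Consider
$$G(m;\xi,w)=F(\xi,w)-\omega(m,\xi),$$
with base variable $m\in V$ and fibre variables $(\xi,w)$. For each $m$ there is exactly one critical point. The critical value is zero, and so is the differential of $G$ in the base directions. For $m\neq0$ the critical point is nondegenerate.

By Lemma 2.2, $K_G$ is a shift of $\Bbbk_{\{t\geq0\}}$. Now $K_G$ is the Fourier–Legendre transform of $K_F$, and $\Bbbk_{\{t\geq0\}}$ is that of $\delta$. The claim follows from (S1).

**Step 2** (Rank one). Let $F$ generate $g$ over a contractible open set $U$. Since $g$ fixes only the zero vector, Lemma 2.2 applies to $F$. *We claim that the restriction of $K_F$ to $\{\xi=0\}$ is a shift of $\Bbbk_{\{t\geq0\}}$.*

The function $F(0,\cdot)$ has only the trivial critical point. So it suffices to show that the stalk at $(0,1)$ is one-dimensional.

Work in one fibre. Since $F\#F$ generates $g^2=\mathrm{id}$, Step 1 shows that
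$$\{(\xi,w,w') : F(\xi,w)+F(-\xi,w')\leq2\}$$
has one-dimensional $H_c^*(-;\mathbb Z_2)$. Its one-point compactification is therefore a mod 2 cohomology sphere. The involution $(\xi,w,w')\mapsto(-\xi,w',w)$ acts on this set, with fixed set $\{F(0,w)\leq1\}$.

By Smith theory [Br, Chapter III], the fixed set also has one-dimensional $H_c^*(-;\mathbb Z_2)$. Its integral cohomology is finitely generated, by the proof of Lemma 2.2. Hence its rational cohomology is one-dimensional too.

**Step 3** (A global sheaf). Let $F$ and $F'$ generate $g$ over $U$. By Step 1, both $K_F*K_F$ and $K_F*K_{F'}$ are shifts of $\delta$. Thus convolution with $K_F$ is an equivalence of $\mathcal T$, and $K_{F'}$ is a shift of $K_F$. Moreover,
$$\operatorname{Hom}^*(K_F,K_F)\cong\operatorname{Hom}^*(\delta,\delta)=H^*(U).$$

Shift $K_F$ so that its restriction to $U\times\{(0,1)\}$ lies in degree zero, and trivialize that restriction. Any two complexes normalized in this way are uniquely isomorphic, and there are no morphisms of negative degree between them. They therefore glue, by descent for derived $\infty$-categories of sheaves.

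We obtain $K\in\mathcal T$ on $V\times\mathbb R$. Since $X$ is simply connected, there is an integer $d$ with
$$K*K\cong\delta[d],\qquad K_{\{\xi=0\}}\cong\delta.\tag{5.1}$$
By homogeneity, $K$ is invariant under $(\xi,t)\mapsto(r\xi,r^2t)$ for $r>0$. On $\{\xi\neq0\}$ it is thus pulled back from $S\times\mathbb R$, where $S=S(V)$. We also write $K$ for this restriction.

**Step 4** (The chord map). Let
$$E=\{x\in V:|gx-x|=1\},\qquad \pi:E\to S,\quad \pi(x)=gx-x .$$
Radial projection identifies $(E,g)$ with the involution in the proposition. We have $\pi\circ g=-\pi$. The vector $s\,gx-x$ is nonzero for $0\leq s\leq1$, because $g$ fixes no ray. So $\pi$ is a homotopy equivalence.

By Lemma 2.2, the microsupport of $K$ on $S\times\mathbb R$ is, off the zero section, the cone over a Legendrian copy of $E$. The point $x$ corresponds to
$$\xi=\pi(x),\qquad t=\tfrac12\omega(x,gx),$$
with fibrewise covector $dt-\omega(m(x),d\xi)$. The component of the covector along $X$ is determined by the Legendrian condition.

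This Legendrian is embedded, since $\xi$ and $m$ determine $x$. It is also analytic. Hence $K$ is constructible and simple along it. Furthermore, $K$ vanishes for $t\ll0$ and is locally constant of rank one for $t\gg0$.

The map $\iota$, followed by the antipodal map on covectors, sends $(\xi,m)$ to $(-\xi,m)$. It therefore acts on the Legendrian as $g$.

Let $q:S\times\mathbb R\to S$ be the projection. Define constructible complexes on $S$ by
$$\mathcal R=q_*\mathcal Hom(K,K),\qquad \mathcal I=q_!\mathcal Hom(K,K),\qquad \mathcal R_-=q_*(D'K\otimes K).$$
They have three properties.

- **(a)** $\mathcal R\cong\mathbb Q_S\oplus\mathcal I$, and composition gives a pairing $\mathcal I\otimes\mathcal R\to\mathcal I$. Indeed, the cone of $\mathcal I\to\mathcal R$ is evaluation at $t=+\infty$, which is split by the identity of $K$.
- **(b)** There is a triangle $\mathcal R_-\to\mathcal R\to\pi_*\mathbb Q_E\xrightarrow{+1}$, by (S2). Its second arrow is unital and multiplicative.
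- **(c)** $\mathcal R_-$ is a shift of $D\mathcal I$. Indeed, $D'K\otimes K$ is a shift of $D\mathcal Hom(K,K)$, and $q_*D=Dq_!$.

**Step 5** (Acyclicity). *We claim that $H^*(S;\mathcal I)=0$.*

Compute on $V\times\mathbb R$. Convolution with $K$ is an equivalence of $\mathcal T$, so (5.1) gives
$$\operatorname{Hom}^*(K,K)\cong H^*(X)$$
and
$$\operatorname{Hom}^*(\delta,K)\cong\operatorname{Hom}^*(K,\delta[d])\cong\operatorname{Hom}^*(\delta,\delta[d])\cong H^{*+d}(X).$$
Apply $\operatorname{Hom}^*(-,K)$ to the triangle $K_{\{\xi\neq0\}}\to K\to\delta$. By scaling invariance, $\operatorname{Hom}^*(K_{\{\xi\neq0\}},K)=H^*(S;\mathcal R)$. Therefore
$$\dim H^*(S;\mathcal R)\leq2\dim H^*(X)=\dim H^*(S),$$
where the equality holds because $S\to X$ has a section. The claim now follows from (a).

**Step 6** (Symmetry). *We claim that the morphism $\mathcal R\to\pi_*\mathbb Q_E$ is isomorphic to its pullback under the antipodal map of $S$, by an isomorphism that is $g^*$ on the target.*

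Let $e:X\to V\times\mathbb R$ be the identity section. For any complex $\mathcal F$ on $V\times\mathbb R$, base change and adjunction give
$$\operatorname{Hom}(\mathcal F*K,\ e_*\mathbb Q)\cong\operatorname{Hom}(\mathcal F,\ \iota^*D'K[2n+1]).$$
The morphism $K*K\cong\delta[d]\to e_*\mathbb Q[d]$ thus yields
$$\theta:K\to K':=\iota^*D'K[2n+1+d].$$

For $\mathcal F\in\mathcal T$, the map induced by $\theta$ is the composite
$$\operatorname{Hom}(\mathcal F,K)\to\operatorname{Hom}(\mathcal F*K,\delta[d])\to\operatorname{Hom}(\mathcal F*K,e_*\mathbb Q[d]).$$
The first arrow is bijective because $K$ is invertible. The second is bijective by (S1), since the cone of $\delta\to e_*\mathbb Q$ has microsupport in $\{\tau\leq0\}$. So the cone of $\theta$ is right orthogonal to $\mathcal T$, and its microsupport lies in $\{\tau\leq0\}$.

Restrict to $S\times\mathbb R$. There, the nonzero covectors in the microsupports of $K$ and $K'$ have $\tau>0$. Hence the cone of $\theta$ is locally constant, and has the form $q^*\mathcal C$.

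We know that $q_!K=0$, and dually $q_*K'=0$. By adjunction,
$$q_*\mathcal Hom(K,q^*\mathcal C)=0=q_*\mathcal Hom(q^*\mathcal C,K').$$
It follows that $\theta$ induces isomorphisms
$$q_*\mathcal Hom(K,K)\xrightarrow{\ \sim\ }q_*\mathcal Hom(K,K')\xleftarrow{\ \sim\ }q_*\mathcal Hom(K',K').$$

Off the zero section, $\theta$ also induces isomorphisms of the corresponding sheaves $\mu hom$. Their composite is the identity of $\mathbb Q_E$. By (S3) and Step 4, the morphism $q_*\mathcal Hom(K',K')\to\pi_*\mathbb Q_E$ is the antipodal pullback of $\mathcal R\to\pi_*\mathbb Q_E$, with the targets identified by $g^*$. This proves the claim.

**Step 7** (An isotropic subspace). Choose a nowhere vanishing analytic section $s$ of $V$. Put
$$D_\pm=\{\xi\in S:\pm\operatorname{Re}\langle\xi,s\rangle\geq0\},\qquad S_0=D_+\cap D_- .$$
For generic $s$, the equator $S_0$ is transverse to $\pi$ and to a Whitney stratification adapted to $\mathcal I$. Let $A_\pm=\pi^{-1}(D_\pm)$ and $N=\pi^{-1}(S_0)$. Then $gA_+=A_-$, so $A_+$ can be used to compute $\beta$.

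Define three graded subspaces of $H^*(N)$:
$$T=\pi^*H^*(S_0),\qquad P=\operatorname{im}H^*(S_0;\mathcal R),\qquad J=\operatorname{im}H^*(S_0;\mathcal I).$$
By (a), $P=T+J$. By Step 6, $g^*P=P$. *We claim that $J=P^\perp$ for the Poincaré pairing of $N$.*

The Mayer–Vietoris connecting maps form a commutative square
$$\begin{array}{ccc}H^*(S_0;\mathcal I)&\longrightarrow&H^{*+1}(S;\mathcal I)\\ \downarrow&&\downarrow\\ H^*(N)&\longrightarrow&H^{*+1}(E).\end{array}$$
The upper right group is zero by Step 5, and the lower map preserves integrals up to sign. So every class in $J$ integrates to zero over $N$. By (a) and (b), $J\cdot P\subset J$. Hence $J\subset P^\perp$.

The map $N\to S_0$ has degree $\pm1$. So $\pi^*$ is injective and the pairing is nondegenerate on $T$. In particular $P=T\oplus J$.

Write
$$c=\dim T,\qquad r=\dim J,\qquad i=\dim H^*(S_0;\mathcal I).$$
Since $S_0$ is transverse to the stratification, restriction to $S_0$ commutes with duality up to a shift. By (c), we also have $\dim H^*(S_0;\mathcal R_-)=i$.

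In the long exact sequence of (b), the map $H^*(S_0;\mathcal R_-)\to H^*(S_0;\mathcal R)$ has rank $(c+i)-(c+r)=i-r$. Its kernel therefore has dimension $r$. Consequently,
$$\dim H^*(N)=(c+r)+r=\dim P+\dim J .$$
This proves the claim. It follows that $g^*J=J$, and that $J$ is its own annihilator in $T^\perp$.

**Step 8** (The signature). Let $I_\pm$ be the image of $H^*(A_\pm)$ in $H^*(N)$. These subspaces are isotropic, and $g^*$ exchanges them. Put $I'_\pm=I_\pm\cap T^\perp$.

The Umkehr maps of $\pi$ split off the cohomology of $S$, $D_\pm$ and $S_0$ from that of $E$, $A_\pm$ and $N$, compatibly with Mayer–Vietoris. Since $\pi:E\to S$ is a homotopy equivalence, this gives
$$T^\perp=I'_+\oplus I'_-,\qquad I_\pm=H^*(X)\oplus I'_\pm .$$
The summand $H^*(X)$ lies in both $I_+$ and $I_-$, so it lies in the radical of $b$.

Let $\dim N=2k$. Then $\beta(E,g)$ is the signature of $b$ on $(I'_+)^k$. The form is nondegenerate there, because $I'_+$ and $I'_-$ are complementary isotropic subspaces of $T^\perp$.

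By Step 5 and Mayer–Vietoris,
$$H^*(S_0;\mathcal I)=H^*(D_+;\mathcal I)\oplus H^*(D_-;\mathcal I).$$
Hence $J=J_+\oplus J_-$, where $J_\pm=J\cap I'_\pm$. The map $g^*$ exchanges $J_+$ and $J_-$. By Step 7,
$$\dim J_+^k=\tfrac12\dim J^k=\tfrac14\dim(T^\perp)^k=\tfrac12\dim(I'_+)^k .$$
For $u,v\in J_+^k$, both $u$ and $g^*v$ lie in the isotropic subspace $J$, so $b(u,v)=0$.

Thus the nondegenerate form $b$ on $(I'_+)^k$ vanishes on a subspace of half the dimension. Its signature is zero, which proves Proposition 4.1. ∎
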